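# Metric spaces with curvature bounded above as finite unions of almost Euclidean simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally compact, geodesically complete space with curvature bounded above is locally a finite union of almost isometrically embedded Euclidean simplices. The dimension is arbitrary and may vary from point to point. The number and size of the simplices are controlled by the doubling constant, and their skeleta cover the quantitative singular strata.

## 1. Introduction

Let $X$ be a GCBA space, that is, a separable, locally compact, locally geodesically complete metric space with curvature bounded above. By an example of Kleiner, $X$ need not be locally triangulable, even in dimension two (see [NSY1, Example 4.4]). We show that it is nevertheless locally a finite union of overlapping, almost Euclidean simplices.

Lytchak and Nagano [LN] proved that $X$ is a Lipschitz manifold on an open dense set and that its singular strata are countably rectifiable. In dimension two, Nagano, Shioya and Yamaguchi [NSY1, Theorem 1.1] described a whole neighborhood of each point with connected space of directions. A small ball is a finite union of almost isometrically embedded or branched immersed disks, and its singular set is a finite union of Lipschitz arcs. The two-dimensional theory is continued in [NSY2] and [LS]. In higher dimensions, Nagano [N2] determined the local topology at a dense set of singular points of codimension one.

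A map $f$ between metric spaces is an *$\varepsilon$-embedding* if
$$\big||f(a)f(b)|-|ab|\big|\le\varepsilon|ab|\quad\text{for all }a,b.$$
A space is *$N$-doubling* if every bounded subset is a union of $N$ sets of at most half its diameter. Small balls in GCBA spaces are doubling [LN, Section 5].

Let $\operatorname{rk}_\varepsilon(q)$ be the largest $j$ such that the unit ball of the tangent cone $T_qX$ is within pointed Gromov–Hausdorff distance $\varepsilon$ of the unit ball of a cone $\mathbb R^j\times T'$. The sets $\{\operatorname{rk}_\varepsilon\le j\}$ are analogues of the quantitative strata of [CN].

Our main result is the following.

**Theorem 1.1.** *For every $N$ and $\varepsilon\in(0,1/10)$ there is $M$ with the following property. Let $B(p,2r)$ be a compact, $N$-doubling, $\mathrm{CAT}(\kappa)$ ball in a GCBA space, with $\kappa r^2\le1$. Then there are at most $M$ Euclidean simplices $\Delta_\nu$ and $\varepsilon$-embeddings $f_\nu:\Delta_\nu\to B(p,2r)$ such that:*

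1. *the images cover $B(p,r)$;*
2. *every $\Delta_\nu$ of positive dimension has inradius at least $r/M$;*
3. *for every $j$, the images of the $j$-skeleta cover $\{\operatorname{rk}_\varepsilon\le j\}\cap B(p,r)$.*

**Corollary 1.2.** *Let $p$ be any point of a GCBA space, let $d=\dim T_pX$, and let $\varepsilon\in(0,1/10)$. There are finitely many Euclidean simplicial cones $C_\nu$, and $\varepsilon$-embeddings $f_\nu$ of neighborhoods of their vertices with $f_\nu(0)=p$, such that for all small $r$*
$$B(p,(1-\varepsilon)r)\subset\bigcup_\nu f_\nu\big(C_\nu\cap B(0,r)\big)\subset B(p,(1+\varepsilon)r).$$
*The non-manifold points near $p$ lie in the images of the faces of dimension at most $d-1$.*

**Corollary 1.3.** *A proper, geodesically complete $\mathrm{CAT}(0)$ space is doubling if and only if, for every $\varepsilon>0$, it is a finite union of $\varepsilon$-embedded Euclidean simplicial cones.*

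For purely $d$-dimensional spaces with volume growth close to that of $\mathbb R^d$, Nagano [N1] obtained a single almost isometry with $\mathbb R^d$.

**Remark 1.4.** Theorem 1.1 extends the finite covering of [NSY1] to all dimensions, with no condition on the spaces of directions. Also in dimension two it gives uniform bounds, at radii where the ball need not resemble a tangent cone. It does not assert the further properties proved in [NSY1]: that the pieces are intrinsically $\mathrm{CAT}(\kappa)$, and that the ball and the singular set are exactly the unions of their pieces. The constant $M$ is not effective. It must depend on $N$, since the conclusion bounds the doubling constant of $B(p,r)$.

The proof has three parts. First, a rough copy of a Euclidean set, of any codimension, can be replaced by an almost isometric one. Second, a thin wedge can be prolonged along generic geodesics until it reaches a large regular region. Third, near a cone we cover a ball by infinitely many small wedges, supplied by induction, and graft these onto finitely many large ones.

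The minimization in Sublemma 3.2 is modelled on Kleiner's barycentric simplices [K]. The decomposition in Section 6 follows the idea of neck decompositions [CJN]. Monotone radial maps and colored covers also appear in Lebedeva's proof of bi-Lipschitz stability for lower curvature bounds [Le].

Section 2 collects basic facts. Section 3 straightens rough flats, and Section 4 sets up the induction. Sections 5 and 6 carry out the prolongation and the grafting. Section 7 proves the results above.

## 2. Basic properties of CAT(κ)-spaces

We refer to [BH] for comparison geometry. Balls are closed. Fix $N$, and let $n=n(N)\ge1$ bound the dimension of $N$-doubling spaces. We write $\tau(\delta)$ for any function that depends only on $N$ and tends to $0$ with $\delta$. The symbol $\lesssim$ hides a constant depending only on $N$.

A pointed space $(X,x)$ is *$R$-admissible* if $X=B(x,R)$ is compact, $N$-doubling and $\mathrm{CAT}(R^{-3})$, and the open $R$-ball is locally geodesically complete. A sequence is *admissible* if its terms are $R_i$-admissible with $R_i\to\infty$.

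Let $\mathcal L$ be the set of pointed, proper, geodesically complete, $N$-doubling $\mathrm{CAT}(0)$ spaces, including the point. It is compact, and admissible sequences subconverge to its members [LN, Sections 4–5]. We regard sequences in $\mathcal L$ as admissible by passing to large balls.

A point $z$ is *$m$-regular* if its tangent cone is $\mathbb R^m$, and *regular* if this holds for some $m$. Let $e(z)$ be the dimension of the maximal Euclidean factor of the tangent cone. If $T=\mathbb R^k\times\operatorname{Cone}(\Sigma)$ with $k$ maximal, we call $\mathbb R^k\times\{0\}$ the *spine*. Off the spine, $e\ge k+1$.

The *canonical measure* is $\sum_m\mathcal H^m|_{X^m}$, where $X^m=\{z:\dim T_zX=m\}$. We use the following results.

- **(A)** The dimension of $\mathrm{CAT}(\kappa)$ spaces does not increase under ultralimits [Ly, Lemma 11.1].
- **(B)** In a GCBA space, the canonical measure is locally finite, and the regular points are dense and have full measure [LN, Theorems 1.2–1.4].
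- **(C)** The set $\{e\le j\}$ is a countable union of bi-Lipschitz images of compact subsets of $\mathbb R^j$ [LN, Theorem 1.6].
- **(D)** Along convergent sequences in $\mathcal L$, the canonical measures converge weakly [LN, Theorem 1.5 and its local form in Section 12].
- **(E)** Let $\ell_1,\dots,\ell_m$ be lines through a point of a $\mathrm{CAT}(0)$ space. Suppose that the Busemann functions $b_l^\pm$ of $\ell_l$ vanish on the other lines. Then $\bigcap_l\{b_l^++b_l^-=0\}$ is convex and splits as $\mathbb R^m\times Z$, with coordinates $-b_l^+$. This is [BH, II.2.14], applied $m$ times.

At the scales considered, distance functions are convex. Hence moving points a fixed distance toward a fixed point is $1$-Lipschitz.

### Radial contractions

A *radial contraction* from a cone to a pointed space is a surjective $1$-Lipschitz map that sends rays from the vertex isometrically to rays from the base point.

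Let an admissible sequence $(X_i,x_i)$ converge to a cone $T=\mathbb R^k\times T'$. Choose $L_i\to\infty$ slowly, and $o(1)$-approximations $f_i:B(0,2L_i)\to B(x_i,2L_i)$. For $z\in T$ with $|z|\le L_i/2$, let $E_x(z)$ be the point at distance $|z|$ from $x$ on the geodesic to $f_i(L_iz/|z|)$. Put
$$F(x)=\big(L_i-|x\,f_i(L_ie_l)|\big)_{l=1}^k.\tag{2.1}$$

**Lemma 2.1.** *Let $|x_ix_i'|$ and $s_i>0$ be bounded. Along a subsequence, $(X_i/s_i,x_i')$ converges to a product $Y=\mathbb R^k\times Y'$. The maps $E_{x_i'}(s_i\,\cdot)$ converge to a radial contraction $E=\mathrm{id}\times E'$, and $(F-F(x_i'))/s_i$ converges to the projection to $\mathbb R^k$.*

*Proof.* Triangle comparison makes $E$ $1$-Lipschitz, and geodesic completeness makes it surjective. So every ray from the base point is the image of a ray.

Extend the ray $E(te_l)$ to a line. The other half is the image of a ray making angle $\pi$ with $e_l$, so it is $E(-te_l)$. The Busemann functions of this line satisfy $b_l^\pm\circ E\le\mp\langle\cdot,e_l\rangle$. Their sum is nonnegative, so equality holds. By (E), $Y$ splits and $E$ preserves the projection to $\mathbb R^k$. Being $1$-Lipschitz, $E$ is a product map. Finally, the normalized coordinates of $F$ converge to $-b_l^+$. ∎

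For cones in $\mathcal L$, write $T'\le T$ if there is a radial contraction $T\to T'$. This relation is closed and transitive. It is antisymmetric, because a surjective $1$-Lipschitz self-map of a compact space is an isometry [BBI, Theorem 1.6.15].

A ball of radius $r$ is *$\delta$-Euclidean* if it is within pointed Gromov–Hausdorff distance $\delta r$ of a Euclidean ball of radius $r$. A *$\delta$-chart* is a $\delta$-embedding of an open subset of a Euclidean space, with open image. Since balls are connected, a chart $\Psi$ defined on $B(a,r)$ covers $B(\Psi(a),(1-\delta)r)$.

**Lemma 2.2.** *Let $X_i\to Y$ be admissible and let $z_i\to z$.*

1. *Every limit of $(X_i/s_i,z_i)$ with $s_i\to0$, and every limit of $T_{z_i}X_i$, splits off $\mathbb R^{e(z)}$. If $z$ is $m$-regular, the limit is $\mathbb R^m$.*
2. *If the $z_i$ are $m$-regular and $e(z)\ge m$, then $z$ is $m$-regular.*
3. *Let $B(z,r)$ be $\delta$-Euclidean of dimension $m$, with $\delta$ small. Let $V$ be $B(z,r/2)$, or $B(z_i,r/2)$ with $i$ large. Then all balls of radius at most $r/4$ centered in $V$ are $\tau(\delta)$-Euclidean of dimension $m$. Every $\delta$-embedding of an open subset of $\mathbb R^m$ into $V$ is a chart.*

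*Proof.* (1) Rescale slowly, so that $(X_i,z_i)$ converges to $T_zY$, and apply Lemma 2.1.

(2) Every limit in (1) is $\mathbb R^m\times Y'$, with $Y'$ a point or unbounded. So its unit ball is either the Euclidean $m$-ball or a definite distance from it. The first case occurs if $s_i\to0$ quickly. Balls vary continuously with the scale, so it occurs for all choices of $s_i$. A slow choice gives $T_zY$.

(3) The first assertion follows from (1) by contradiction. For the second, suppose that points $q$ outside the image approach an interior parameter's image. Take an image point $q'$ nearest to $q$. The ball $B(q',2|qq'|)$ is almost Euclidean of dimension $m$, so the image is $\tau(\delta)|qq'|$-dense in it. This contradicts the choice of $q'$. ∎

### Generic geodesics

A point of a curve is an *$m$-crossing* if its tangent cone is $\mathbb R^{m-1}\times\operatorname{Cone}(Z)$, the two directions of the curve are opposite and lie off $\mathbb R^{m-1}$, and the backward direction projects to an isolated point of $Z$. Both directions then lie in an $m$-flat of the tangent cone.

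**Lemma 2.3.** *Let $a$ be an $m$-regular point of $Y\in\mathcal L$, with $m\ge1$. For almost every direction at $a$, every ray $c$ in that direction has the following form.*

*There is $s_1\in(0,\infty]$ such that $c|_{[0,s_1)}$ consists of $m$-regular points and of $m$-crossings whose forward direction also projects to an isolated point. There are finitely many crossings in each bounded interval. If $s_1<\infty$, then $c(s_1)$ is an $m$-crossing whose forward direction projects to a component of $Z$ of positive dimension.*

*Proof.* The map $\mathrm{dir}:Y\setminus\{a\}\to S^{m-1}$ is locally Lipschitz. By (C), it sends $\{e\le m-2\}$ to a null set.

We claim the same for the set of points with $e=m-1$ at which the direction to $a$ lies in the spine. Divide it into countably many sets $A$, each bi-Lipschitz to a bounded subset of $\mathbb R^{m-1}$, whose tangent cones stay a definite distance from the cones splitting off $\mathbb R^m$. By Lemma 2.2(1), every blow-up of $A$ at $z\in A$ lies in the spine.

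Push $A\cap B(z,r)$ toward $a$ onto the sphere of radius $|az|-2r$. This preserves $\mathrm{dir}$, and the blow-up of the resulting set lies in an $(m-2)$-plane. So $\mathrm{dir}(A\cap B(z,r))$ has outer measure $o(r^{m-1})$. The $5r$-covering lemma proves the claim.

Let $c$ avoid both exceptional sets. A point with $e\ge m-1$ whose tangent cone is close to $\mathbb R^m$ is $m$-regular. Hence the asserted description persists for a short time past each regular point and each crossing of the first kind. Let $s_1$ be the supremum of the times up to which it holds.

If $s_1<\infty$, then $c(s_1)$ is not $m$-regular, so $e(c(s_1))=m-1$ by Lemma 2.2(2). The directions of $c$ lie off the spine. Lemma 2.2(2), applied to the blow-up, shows that the backward direction is an $m$-regular point of the tangent cone. Thus $c(s_1)$ is a crossing preceded by an interval of regular points. By maximality, its forward direction does not project to an isolated point. ∎

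## 3. Straightening rough flats

The next proposition requires neither geodesic completeness nor doubling.

**Proposition 3.1.** *Let $X$ be a proper $\mathrm{CAT}(\kappa)$ space of dimension at most $n$, with $\kappa=0$ or $0<\kappa(\operatorname{diam}X)^2\le\delta$. Let $K\subset\mathbb R^m$, and let $\rho:\mathbb R^m\to[0,\infty)$ be $1$-Lipschitz. Suppose that $\Psi:\bigcup_{a\in K}B(a,\rho(a))\to X$ satisfies*
$$\big||\Psi(a')\Psi(b')|-|a'b'|\big|\le\delta\big(|ab|+\rho(a)\big)\tag{3.1}$$
*for $a,b\in K$, $a'\in B(a,\rho(a))$ and $b'\in B(b,\rho(b))$. If $\delta$ is small, there is a $\tau(\delta)$-embedding $\psi:K\to X$ with $|\psi(a)\Psi(a)|\le\tau(\delta)\rho(a)$.*

It suffices to treat a sequence of such data with $\delta\to0$ and $m\ge1$. We omit the index, and all estimates $o(\cdot)$ are uniform in the points involved. They are checked by choosing a violating sequence and taking an ultralimit. A statement proved for every sequence of data is uniform, so it may be applied to any number of data at once.

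Let $K^+$ be the union of the balls $B(a,\rho(a)/4)$ with $a\in K$ and $\rho(a)>0$. For $a\in K^+$ and a unit vector $u$, put $p_a(u)=\Psi(a+\rho(a)u/2)$.

Let $|z\Psi(a)|=o(\rho(a))$. For $|v|\le\rho(a)/4$, let $z+v$ be the point at distance $|v|$ from $z$ toward $p_a(v/|v|)$. This translation is $1$-Lipschitz in $z$. We call $z$ *framed at $a$* if
$$\angle p_a(u)\,z\,p_a(u')=\angle(u,u')+o(1)\quad\text{for all }u,u'.$$
The inequality $\le$ always holds, by comparison. For a map $s$ and $|ab|\le\rho(a)/4$, put
$$\operatorname{dev}_s(a,b)=|s(b),\,s(a)+(b-a)|.$$
Call $s$ *horizontal* if each $s(a)$ is framed at $a$ and $\operatorname{dev}_s(a,b)=o(|ab|)$. We prove the following by downward induction on $m$.

> $(H_m)$ There is a horizontal map on $K\cap\{\rho>0\}$.

Extended by $\Psi$ on $\{\rho=0\}$, such a map proves the proposition. Indeed, pairs with $|ab|\le\rho(a)/4$ are controlled by horizontality, and the others by (3.1). For $m>n$, (A) shows that $K\cap\{\rho>0\}$ is eventually empty. We now assume $(H_{m+1})$.

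Given $a_0\in K$ with $r=\rho(a_0)/2>0$, define
$$\Theta(z)=a_0+\frac1{4r}\sum_{l=1}^m\big(|z\Psi(a_0-re_l)|^2-|z\Psi(a_0+re_l)|^2\big)e_l.$$
Then $\Theta\circ\Psi=\mathrm{id}+o(r)$ on $B(a_0,2r)$.

**Sublemma 3.2.** *For each $a\in B(a_0,\rho(a_0)/10)$ there is a point $z$ framed at $a$ with $\Theta(z)=a$.*

*Proof.* Put $e_0=-m^{-1/2}\sum e_l$ and $b_l=a+\rho(a)e_l/2$ for $0\le l\le m$. Take a ball about $a$, of radius comparable to $\rho(a)$, inside the simplex with vertices $b_l$. For $w$ in this ball, let $z(w)$ minimize
$$\max_l\big(|\Psi(b_l)\,\cdot|^2-|b_lw|^2\big).$$
By strict convexity, $z(w)$ is unique, and hence continuous in $w$.

In the limit at scale $\rho(a)$, the image of $\Psi$ near $a$ is a convex flat ball. Projection to it shows that $\Psi(w)$ is the only point where the maximum is nonpositive. So $|z(w)\Psi(w)|=o(\rho(a))$. By Brouwer's theorem, $\Theta(z(w))=a$ for some $w$ with $|wa|=o(\rho(a))$. Put $z=z(w)$.

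By minimality, no direction at $z$ makes acute angles with all the points $p_a(e_l)$. The directions to the points $p_a(u)$ define a homogeneous, norm-preserving, $1$-Lipschitz map $\pi$ from $\mathbb R^m$ to the cone over the ultralimit of $\Sigma_zX$. Thus $\langle\pi e_l,\pi b\rangle\ge\langle e_l,b\rangle$.

Suppose that this inequality is strict for some $l$ and $b$. Choose a small $v$ with $\langle e_j,v\rangle>0$ for all $j\ne l$. The functions $\langle\pi e_j,\cdot\rangle$ are concave, so all of them are positive at the midpoint of $\pi b$ and $\pi(v-b)$. This contradicts minimality.

Equality therefore holds for all $l$ and $b$. In particular, each $\pi(\mathbb Re_l)$ is a line, and equality follows for $-e_l$ as well. By (E), the image of $\pi$ lies in a product $\mathbb R^m\times Z$, and $\pi$ is a right inverse of the projection. So $\pi$ is isometric, which means that $z$ is framed. ∎

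Fix $a\in B(a_0,\rho(a_0)/4)$. A *nearby framed point* is a point framed at some $b$ with $|ab|=o(\rho(a))$.

**Sublemma 3.3.** *The derivative of $\Theta$ varies by $o(1)$ along a geodesic joining two nearby framed points.*

*Let $z$ be framed at $a$, and let $0<h=o(\rho(a))$. The ultralimit of $(X/h,z)$ contains a convex set $P=\mathbb R^m\times Z$ on which $(\Theta-\Theta(z))/h$ converges to the projection, and $x\mapsto x+hv$ converges to translation by $v$. It contains the limit of every geodesic joining two nearby framed points, one of which is at distance $O(h)$ from $z$.*

*Proof.* Let $f_u$ be the distance from $p_a(u)$. On a geodesic joining two nearby framed points, the convex function $f_u+f_{-u}$ has initial derivative at least $-o(1)$ and terminal derivative at most $o(1)$. So its derivative is $o(1)$, and that of each summand is almost constant. Near $\Psi(a)$, every distance function in $\Theta$ has the same derivatives as some $f_u$, up to $o(1)$. This proves the first assertion.

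Since $z$ is framed, the geodesics from $z$ to the points $p_a(u)$ converge to rays forming a flat $\mathbb R^m$. The normalized functions $f_u$ converge to their Busemann functions. Let $P$ be the set given by (E). The assertions about $\Theta$ and translations follow from the definitions. The last assertion follows from the estimate for $f_u+f_{-u}$. ∎

In particular, $\Theta\circ s-\mathrm{id}$ is $o(1)$-Lipschitz for every horizontal map $s$. The induction hypothesis enters as follows.

**Sublemma 3.4.** *Let $K'=\{\hat a=(a,t(a)):a\in A\}$ be the graph of an $o(1)$-Lipschitz function on $A\subset K^+$. Let $(K',\rho',\Psi')$ satisfy (3.1) in $\mathbb R^{m+1}$ with $\delta\to0$. Assume that $\rho'(\hat a)$ and $|\Psi'(\hat a)\Psi(a)|$ are $o(\rho(a))$, and that $\Psi'(\hat a)$ is framed where $\rho'(\hat a)=0$. Assume also that*
$$|\Psi'(\hat b),\Psi'(\hat a)+(b-a)|=o(|ab|+\rho'(\hat a)),\qquad|\Psi'(\hat a+v),\Psi'(\hat a)+v|=o(\rho'(\hat a))$$
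*for $v\in\mathbb R^m$ with $|v|\le\rho'(\hat a)$. Then there is a horizontal map on $A$ within $o(\rho'(\hat a))$ of $\Psi'(\hat a)$.*

*Proof.* Take $\psi'$ from $(H_{m+1})$, extended by $\Psi'$ where $\rho'=0$. For $u\in\mathbb R^m$, the frame point $p'_{\hat a}(u)$ lies within $o(\rho')$ of the geodesic from $\psi'(\hat a)$ to $p_a(u)$. By comparison, the two frames agree up to an angle $o(1)$, and the two translations by $v$ agree up to $o(|v|)$.

So $\psi'(\hat a)$ is framed, and horizontality holds when $|\hat a\hat b|\le\rho'(\hat a)/4$. For other pairs it follows from the first displayed assumption. ∎

**Sublemma 3.5.** *Let $\rho_1\le\rho$ be a nonnegative $2$-Lipschitz function on $A\subset K^+$. Let $s:A\to X$ lie within $o(\rho)$ of $\Psi$, with $\operatorname{dev}_s(a,b)=o(|ab|+\rho_1(a))$. Suppose that each ball $B(y,\rho_1(y)/20)$ with $y\in A$ and $\rho_1(y)>0$ carries a horizontal map within $o(\rho_1)$ of $s$. Then so does $A\cap\{\rho_1>0\}$.*

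*Proof.* Take a Whitney cover by balls $B_j=B(y_j,\rho_1(y_j)/100)$. Color it with boundedly many colors so that the balls $4B_j$ of one color are disjoint. We add one color at a time. Pairs at distance at least $\rho_1/1000$ are controlled by closeness to $s$, so we may work in a single ball $3B_j$.

Let $\psi$ be the map constructed so far, and let $A'$ be its domain in $3B_j$. Let $\psi_j$ be the given horizontal map. Extend $\Theta\psi-\Theta\psi_j$ from $A'$ to an $o(1)$-Lipschitz map $v$ of size $o(\rho_1)$ on $3B_j$. The contraction principle solves
$$\Theta\psi_j(g(a))=\Theta\psi_j(a)+v(a),$$
with $g-\mathrm{id}$ again $o(1)$-Lipschitz and of size $o(\rho_1)$. Replacing $\psi_j$ by $\psi_j\circ g$, we may assume $\Theta\psi=\Theta\psi_j$ on $A'$.

Let $\gamma_a:[0,d(a)]\to X$ be the geodesic from $\psi(a)$ to $\psi_j(a)$. Then $d=o(\rho_1)$. It is $o(1)$-Lipschitz because translations are $1$-Lipschitz. Choose a cutoff $\chi$ equal to $1$ on $B_j$ and $0$ outside $2B_j$, and put
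$$t=\chi d,\qquad\rho'(\hat a)=\tfrac12\min\{t(a),d(a)-t(a)\}.$$
On $B(\hat a,\rho'(\hat a))$ define $\Psi'(a+w,t')=\gamma_a(t')+w$, making any choice where these balls overlap.

To check the assumptions of Sublemma 3.4, put $h=|ab|+\rho'(\hat a)$. We may assume $h=o(\rho(a))$. Apply Sublemma 3.3 at the endpoint of $\gamma_a$ nearer to $\gamma_a(t(a))$. The limits of $\gamma_a$ and $\gamma_b$ lie in $P$ and have constant projections to $\mathbb R^m$, which differ by $\lim(b-a)/h$. By convexity, corresponding points are at distance at most $\lim|ab|/h$. So their $Z$-components coincide. Thus $\Psi'$ converges to an isometric embedding commuting with translations, as required.

Use the map from Sublemma 3.4 on $A'$, and $\psi_j$ on $(A\cap B_j)\setminus A'$. The result equals $\psi$ outside $2B_j$. For $a\in B_j$ and $b\in A'$, its value at $b$ is within $2(1-\chi(b))d(b)=o(|ab|)$ of $\psi_j(b)$. Hence it is horizontal. ∎

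*Proof of $(H_m)$.* By Sublemma 3.5 with $s=\Psi$ and $\rho_1=\rho$, it suffices to find a horizontal map on each ball $A=B(a_0,\rho(a_0)/10)$. Sublemma 3.2 gives framed points $s(a)$ with $\Theta(s(a))=a$. Fix a small $\mu>0$ and set
$$\rho_1(y)=\sup_{a,b\in A}\big(\mu^{-1}\operatorname{dev}_s(a,b)-|ya|-|yb|\big)_+ .$$
Then $\rho_1$ is $2$-Lipschitz, $\rho_1=o(\rho)$, and $\operatorname{dev}_s(a,b)\le\mu(|ab|+\rho_1(a))$.

Suppose $h=\rho_1(y)>0$. Choose $a,b$ with
$$\operatorname{dev}_s(a,b)>\mu(|ya|+|yb|+h/2).$$
Blow up at $s(y)$ at the scale $H=|s(y)s(a)|+|s(y)s(b)|$. By Sublemma 3.3, $\operatorname{dev}_s(a,b)/H$ converges to the distance between the $Z$-components of $s(a)$ and $s(b)$. It follows that $H\ge\mu h/5$, and that one of these components, say the first, is at distance at least $\mu/4$ from that of $s(y)$.

So the geodesic from $s(y)$ to $s(a)$ has length at least $\mu^2h/25$. Along all of it, $\Theta$ has speed at most $(1-\mu^2/16)^{1/2}+o(1)$.

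Now blow up at $s(y)$ at the scale $h$. The same geodesic shows that $Z$ contains a segment of length $c=\mu^3/100$ starting at the base point. Approximate the flat strip $\mathbb R^m\times[0,c]\subset P$ by a map $\Psi'$ into $X$. Apply Sublemma 3.4 with $t=ch/2$ and $\rho'=ch/4$. This gives a horizontal map on $B(y,h/20)$ within $3\mu h$ of $s$.

The construction is uniform in $y$ for fixed $\mu$, so it remains valid when $\mu\to0$ slowly. Sublemma 3.5 then gives a horizontal map on $\{\rho_1>0\}$. Its extension by $s$ is horizontal on $A$. This proves $(H_m)$ and Proposition 3.1. ∎

**Corollary 3.6.** *Let $X_i\to Y$ be admissible, and let $\Psi$ be a $\delta$-embedding of a compact convex Euclidean set $K$ into $Y$. For large $i$ there are $\tau(\delta)$-embeddings $\psi_i:K\to X_i$ converging uniformly to $\Psi$.*

*Suppose that $\delta$-embeddings converging to $\Psi$ are already given on fixed relative neighborhoods of two disjoint compact sets $K_1,K_2\subset K$. Then $\psi_i$ can be chosen to agree with them on $K_1\cup K_2$.*

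*Proof.* Work in the affine hull of $K$, with $B(0,c)\subset K$. Approximate $\Psi$ by arbitrary maps into $X_i$, using the given maps on the two neighborhoods. Let $o_i\to0$ be much larger than the error of approximation, and put $d=\min\{1,\operatorname{dist}(\cdot,K_1\cup K_2)\}$.

The map $A_i(a)=(1-o_id(a))a$ is an $o(1)$-embedding fixing $K_1\cup K_2$. Proposition 3.1 applies on $A_i(K)$ with $\rho=co_id/4$. Compose the result with $A_i$. ∎

By Lemma 2.2(3), these approximations of a chart are eventually charts on any fixed relatively compact open subset of its domain.

## 4. Wedges and roots

Fix $\varepsilon$ and put $\Lambda=40n/\varepsilon$. Choose, from right to left,
$$\delta_{2n+2}\ll\dots\ll\delta_1\ll\delta_0=\delta\ll\varepsilon_1\ll\varepsilon .$$
Each constant is so small that the functions $\tau$ occurring below, evaluated at it, are less than half of the next.

A *wedge* is a convex polyhedral cone generated by rational vectors. It may have empty interior. A *root* in $Y\in\mathcal L$ is a triple $(W,B,\Psi)$, where $W$ is a wedge, $B$ is a Euclidean ball centered in $W$, and $\Psi:W\cap\Lambda B\to Y$ is continuous.

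Given an admissible sequence $X_i\to Y$, a *lift* of the root is a sequence of $\varepsilon_1$-embeddings $W\cap\Lambda B\to X_i$ converging uniformly to $\Psi$. A *modification* of such an embedding is an $\varepsilon$-embedding $\varphi$ of $W\cap\Lambda B$ that agrees with it outside $B$. It *reaches* $q$ if $q=\varphi(a)$ for some $a\in B$ lying in a face of $W$ of dimension at most $\operatorname{rk}_\varepsilon(q)$.

**Definition 4.1.** A finite family of roots, possibly with repetitions, *captures* $B(z,r)$ if the following holds for every admissible sequence $X_i\to Y$, all $z_i\to z$, and all lifts. For large $i$, the lifts have modifications that together reach every point of $B(z_i,r)$.

**Lemma 4.2.** *Let $(Y_j,z_j)\to(Y,z)$ in $\mathcal L$. Suppose that roots in $Y_j$, with fixed wedges and balls, converge uniformly to roots capturing $B(z,r)$. Then they capture $B(z_j,r)$ for large $j$.*

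*Proof.* Otherwise, choose a sufficiently late failing term from a failing sequence for each of infinitely many $j$. These terms contradict capture in $Y$. ∎

The next lemma prevents the distortion from accumulating.

**Lemma 4.3.** *Let $\psi$ be an $\varepsilon/2$-embedding of a convex set $K$. Let $B_j$ be balls centered in $K$, none containing $K$, such that the $\Lambda B_j$ are disjoint. Replace $\psi$ on each $K\cap\Lambda B_j$ by an $\varepsilon$-embedding that agrees with $\psi$ outside $B_j$. The resulting map is an $\varepsilon$-embedding.*

*Proof.* Let $r_j$ be the radius of $B_j$. The two maps agree on $K\cap\partial B_j$, so they differ by at most $8r_j$ on $K\cap B_j$. If $a\in B_j$ and $b\notin\Lambda B_j$, then $|ab|\ge(\Lambda-1)r_j$. So for pairs not in a common $\Lambda B_j$, the additional relative error is at most $16/(\Lambda-1)<\varepsilon/2$. ∎

Let $T=\mathbb R^k\times\operatorname{Cone}(\Sigma)$, with $k$ maximal. A *model* is a map
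$$\Psi=\mathrm{id}\times g:\mathbb R^k\times\Omega\to T,$$
where $\Omega$ is an open convex cone of angular diameter less than $\pi/2$, and $g$ is a homogeneous, norm-preserving $\delta_{2k+1}$-chart. A *standard root* is $(\mathbb R^k\times C,B,\Psi(\cdot+w_0))$, where $\emptyset\ne C\setminus\{0\}\subset\Omega$, $w_0\in\Omega$, and $B$ is centered at $0$. For $T=\mathbb R^k$, the standard root is $(\mathbb R^k,B(0,2),\mathrm{id})$.

Call $T$ *good* if finitely many standard roots capture $B(0,1)$. Euclidean spaces are good by Lemma 2.2.

Let $Y=\mathbb R^l\times Y'$ be any splitting. Consider a root $(\mathbb R^l\times C,B,\mathrm{id}\times\Psi')$, where $B$ has radius $b$ and is centered on $\mathbb R^l$. It is *straight* if:

- $\Psi'$ is a $\delta_{2l}$-chart on a convex open set $U\supset C\cap B(0,\Lambda b)$;
- for each unit vector $v\in C$ there are $\theta>0$ and $t>\Lambda b+\theta$ such that $B(tv,\theta)\subset U$ and
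$$\big||\Psi'(0)\Psi'(sv)|-s\big|<\delta\theta\qquad(0\le s\le t).\tag{4.1}$$

Call $(Y,z)$ *rooted* if, for every splitting, finitely many straight roots capture $B(z,1)$. Let $\mathcal U$ be the interior of the set of rooted spaces in $\mathcal L$.

**Lemma 4.4.** *Every good cone belongs to $\mathcal U$.*

*Proof.* Let $Y_j=\mathbb R^l\times Y_j'$ converge to a good cone $T$. It suffices to find the required roots along a subsequence. The limit factor $\mathbb R^l$ lies in the spine. After a rotation of $\mathbb R^k$, each standard root is $\mathrm{id}_{\mathbb R^l}\times\Psi'$, with $\Psi'(u,w)=(u,g(w+w_0))$.

Let $v=(u,w)$. If $w=0$, the left side of (4.1) vanishes. Otherwise it is bounded independently of $s$, while $\theta$ can be taken proportional to $t$. So (4.1) holds for large $t$. By compactness, finitely many pairs $(t,\theta)$ serve all $v$.

Corollary 3.6 approximates $\Psi'$, on a sufficiently large compact convex set, by $\delta_{2l}$-charts in $Y_j'$. These satisfy (4.1) for large $j$. Now apply Lemma 4.2. ∎

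**Lemma 4.5.** *Let $\xi\in\Sigma$ and $z=(0,\xi)\in T$.*

1. *If $z$ is regular, it lies in the image of a model.*
2. *If $T_zT$ is rooted, some ball about $z$ is captured by finitely many roots $(\mathbb R^k\times C,B,\Psi)$ with $\Psi$ a model and $C\setminus\{0\}\subset\Omega$. Moreover, $\Lambda B\subset B((0,u),1/2)$ for a unit vector $u\in C$.*

*Proof.* We have $T_zT=\mathbb R^{k+1}\times T_\xi\Sigma$. The doubling constant of $\Sigma$ is bounded in terms of $N$. So Corollary 3.6 approximates a $\delta_{2k+2}$-chart $\Psi':U\to T_\xi\Sigma$, after shrinking $U$, by charts $g_\lambda:U\to\lambda\Sigma$ for large integers $\lambda$. Put
$$\Omega=\{t(1,u/\lambda):t>0,\ u\in U\},\qquad g(w)=|w|\,g_\lambda(u)\quad\text{for }w=t(1,u/\lambda).$$
For large $\lambda$ this defines a model. Taking $\Psi'=\mathrm{id}$ proves (1).

For (2), use the charts of the straight roots $(\mathbb R^{k+1}\times C',B',\mathrm{id}\times\Psi')$ in $T_zT$. Choose a rational polytope in $C'\cap U$ that agrees with $C'$ near $\Lambda B'$. Let $C$ be the subcone of $\Omega$ over this polytope, and put $B=(0,(1,0))+B'/\lambda$.

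After rescaling by $\lambda$, the wedge $\mathbb R^k\times C$ coincides near $\Lambda B$ with $\mathbb R^{k+1}\times C'$, including its faces. The rescaled models converge to $\mathrm{id}\times\Psi'$. Lemma 4.2 applies. ∎

## 5. Thin tubes

Fix $T=\mathbb R^k\times\operatorname{Cone}(\Sigma)$, with $k$ maximal and $\Sigma\ne\emptyset$. For an open convex cone $\Omega$, let $\Omega(c)$ be the convex cone $\{w:B(w,c|w|)\subset\Omega\}$.

Choose $c_1>0$ so that, for $1\le m\le n$, the part of $\{1\le|w|\le2\}\subset\mathbb R^m$ over a spherical cap of radius $\delta$ has volume greater than $2c_1$. By (B) and Lemma 4.5(1), there are finitely many models $\Psi_\alpha=\mathrm{id}\times g_\alpha$ and a small $c_0>0$ such that
$$B(0,3)\setminus\bigcup_\alpha g_\alpha(\Omega_\alpha(3c_0))\ \text{ has canonical measure less than }c_1\text{ in }\operatorname{Cone}(\Sigma).\tag{5.1}$$

Fix any such family. A *label* is a triple $(\alpha,C,w_0)$, where $C$ is a nonzero wedge with $C\setminus\{0\}\subset\Omega_\alpha(c_0)$, and $w_0\in\Omega_\alpha(c_0)$ is rational with $|w_0|\ge2$. There are countably many labels.

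**Proposition 5.1.** *There is $\sigma_0>0$ with the following property. Let $E=\mathrm{id}\times E':T\to Y=\mathbb R^k\times Y'$ be a radial contraction onto a space in $\mathcal L$. Assume that it changes distances in $B(0,s)$ by at most $\sigma_0s$ for all large $s$. For each $\alpha$, let*
$$\psi_\alpha:\mathbb R^k\times\{w\in\Omega_\alpha(c_0):|w|>1\}\to Y$$
*be an $\varepsilon_1$-embedding with $|\psi_\alpha(a)\,E\Psi_\alpha(a)|\le\sigma_0|a|$.*

*Then a ball captured by straight roots $(\mathbb R^k\times C,B,\mathrm{id}\times\Psi')$ with $C\neq\{0\}$ is also captured by finitely many roots $(\mathbb R^k\times C'',B'',\psi_\alpha(\cdot+w_0))$, where $(\alpha,C'',w_0)$ is a label.*

The roots constructed in Lemma 4.4 have $C\ne\{0\}$ whenever $Y'$ is not a point. From now on we include this condition in the definition of a straight root.

*Proof.* Fix one straight root, with $C\subset\mathbb R^m$. Fix a unit vector $v\in C$ and numbers $t,\theta$ as in (4.1). Put $p=\Psi'(0)$.

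**Step 1: a core curve.** We construct a unit speed broken geodesic $c:[t,L]\to Y'$ starting at $\Psi'(tv)$, with these properties.

- The distance from $p$ grows along $c$ at rate at least $1-\delta$.
- Apart from finitely many crossings, each point of $c$ is the center of a $\tau(\delta)$-Euclidean ball. The dimension of these balls is at least $m$ and does not decrease.
- Near a crossing $c(s_*)$, the radius of such a ball about $c(s)$ can be taken proportional to $|s-s_*|$.

Whenever the endpoint lies in such a ball, (B) lets us prolong $c$ inside the ball to a regular point $a$, of some dimension $m'$. Consider the rays of Lemma 2.3 whose angle at $a$ with the direction to $p$ exceeds $\pi-\delta$. By convexity, the distance from $p$ grows along them at rate at least $\cos\delta$.

Suppose one of them has $s_1<\infty$. Follow it to its last crossing. Perturb the $Z$-component of the forward direction to a regular point of $Z$. The new direction is still opposite to the backward one, and is a regular point of the tangent cone of dimension greater than $m'$. Follow a geodesic in that direction for a short time, and repeat. This happens at most $n$ times.

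We thus reach a point $a$ for which all these rays have $s_1=\infty$. The logarithmic map at $a$ is $1$-Lipschitz. So the $m'$-regular points of these rays at distance between $\ell$ and $2\ell$ from $a$ have outer $\mathcal H^{m'}$-measure greater than $2c_1\ell^{m'}$. By (D) and (5.1), if $\sigma_0$ is small and $\ell$ is large, one of them lies in some $E'g_\alpha(\Omega_\alpha(3c_0))$. End $c$ there.

Then $c(L)=E'g_\alpha(L'u)$ for a unit vector $u\in\Omega_\alpha(3c_0)$. By convexity, $|c(s)\,E'g_\alpha(su)|$ is bounded independently of $s$ and $\ell$. Take $\ell$ so large that this bound is less than $\delta c_0L$. Extend $c$ by $\Psi'(sv)$ for $s<t$, and by $E'g_\alpha(su)$ for $s>L$.

**Step 2: a rough tube.** By Lemma 2.2(3), there is a $\frac1{10}$-Lipschitz function $R_*$ on $[t,L]$ such that all balls about $c(s)$ of radius at most $10R_*(s)$ are $\tau(\delta)$-Euclidean. We can arrange that:

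- $R_*>0$ away from the crossings;
- $R_*(s)\ge c_2|s-s_*|$ near each crossing, for some $c_2>0$;
- $R_*(t)=\theta/100$ and $R_*(L)=c_0L/100$.

Put $R=\max\{R_*,c_2\ell_0\}$ for a small $\ell_0>0$. Set $s_0=t$ and $s_{j+1}=\min\{L,s_j+R(s_j)/2\}$.

We choose maps $G_j:B(s_jv,2R(s_j))\to Y'$ successively, starting with $G_0=\Psi'$. Up to errors $\tau(\delta)R(s_j)$, each is isometric, sends $sv$ to $c(s)$, and agrees with its predecessor on their common domain.

In an almost Euclidean ball, take a Euclidean approximation that sends an axis close to $c$. Precompose it with a linear isometric embedding of $\mathbb R^m$ that sends $v$ to this axis and matches the preceding map.

Within $2\ell_0$ of a crossing, use restrictions of a single approximation of the flat in the tangent cone. Its error is $o(\ell_0)$. Where we enter, this flat has the full local dimension, so it can be matched in the same way.

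At the end use $E'g_\alpha Q$, where $Q$ is a linear isometric embedding. Perturb $Q$ to have rational entries, keeping $Qv$ very close to $u$. Errors do not accumulate, since each map is obtained from a fresh approximation by precomposing with an isometric embedding.

Let $\omega^2=\tau(\delta)\ge\delta$ bound these relative errors. Call $\langle w,v\rangle$ the *height* of $w$. Define $G$ to be $\Psi'$ at heights up to $t$, $G_j$ at heights in $(s_j,s_{j+1}]$, and $E'g_\alpha Q$ above $L$. Extend $R$ outside $[t,L]$ by letting it fall to zero with slope $1/10$, and put $\rho(w)=\omega R(\langle w,v\rangle)$.

On a sufficiently thin conical neighborhood $C_v$ of $v$ in $C$, the map $G$ satisfies (3.1) with constant $\lesssim\omega$ for all pairs not both above height $L$. Indeed, if both heights are at most $t$, then $G$ is the given chart. Otherwise take $s\in[t,L]$ between the two heights. Points at distance at most $R(s)/4$ are controlled by a single $G_j$, with error $\lesssim\omega^2R(s)$. More distant points can be replaced by points of the axis, with relative error $\lesssim\omega$. On the axis, the estimate follows from (4.1) and Step 1.

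**Step 3: a connecting embedding.** By compactness, $C$ has a subdivision into finitely many rational simplicial cones $C'$, each contained in some $C_v$. Fix one, and put $W'=\mathbb R^k\times C'$.

Choose a rational $v'\in C'$ of height between $1$ and $2$. Let $B^+$ be a ball slightly larger than $\Lambda B$, and set
$$S(a)=a+\min\{\lceil2L\rceil,\ \delta\operatorname{dist}(a,B^+)\}\,v'.$$
This is a $3\delta$-embedding of $W'$ into itself. Since $L$ is large, points of $S(W')$ of height at most $3L/2$ have norm $\lesssim L/\delta$.

Near $S(W')$, consider the map equal to $(y,G(w))$ at heights up to $L$, and to $\psi_\alpha(y,Qw)$ above $L$. For points $a,b$ on opposite sides of height $L$, using $\psi_\alpha$ adds an error $\lesssim\sigma_0(|ab|+L/\delta)$. For such pairs, $\omega c_0L\lesssim|ab|+\rho(a)$. So if $\sigma_0\le\delta^3c_0$, the map satisfies (3.1) with constant $\lesssim\varepsilon_1$.

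Apply Proposition 3.1 and compose with $S$. We obtain a $\tau(\varepsilon_1)$-embedding $\Xi:W'\to Y$. It equals $\mathrm{id}\times\Psi'$ near $W'\cap\Lambda B$. Outside $\frac12B''$, for a large concentric ball $B''\supset2\Lambda B$, it equals $\psi_\alpha(y,Qw+w_0)$, where $w_0=\lceil2L\rceil Qv'$. Identifying $C'$ isometrically with $C''=QC'$ gives a root of the required form.

**Step 4: capture.** Let $X_i\to Y$ and lifts of the new roots be given. Corollary 3.6 provides lifts of the old roots, on slightly larger domains. Choose modifications of these that reach every point of the given ball.

For each $W'$, apply Corollary 3.6 to $\Xi$ on $W'\cap\Lambda B''$. We get an $\varepsilon/2$-embedding that agrees with the old lift on $\Lambda B$, and with the given new lift outside $B''$. By Lemma 4.3, we may insert the restriction of the old modification. Subdivision does not increase the dimension of the smallest face containing a point. Hence every point reached before is still reached. ∎

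## 6. Filling via wedges

**Proposition 6.1.** *If every cone $T'<T$ belongs to $\mathcal U$, then $T$ is good.*

Write $T=\mathbb R^k\times\operatorname{Cone}(\Sigma)$ with $k$ maximal. We may assume $\Sigma\ne\emptyset$. For $z$ off the spine, $T_zT\le T$ by Lemma 2.1, and $T_zT\ne T$ because $e(z)>k$.

Lemma 4.5(2) therefore gives finitely many roots capturing balls whose halves cover $\{0\}\times\Sigma$. We call them the *outer roots*. Add further models to theirs and take $c_0$ small, so that (5.1) holds and each outer root can be assigned a label.

Put $B_0=B(0,20+1/\delta)$ and $R_0=2\Lambda(20+1/\delta)$. Each label determines a standard root
$$\big(\mathbb R^k\times C,\ B_0,\ \Psi_\alpha(\cdot+w_0/|w_0|)\big).$$
Enumerate the labels. Let $\mathcal R_j$ consist of $j$ copies of each of the first $j$ standard roots.

Suppose $T$ is not good. Then no $\mathcal R_j$ captures $B(0,1)$. A diagonal choice gives an admissible sequence $(X_i,x_i)\to T$, and $\varepsilon_1$-embeddings within $1/i$ of the roots of $\mathcal R_i$, no modifications of which reach all of $B(x_i,1)$. We call these the *given lifts*, and derive a contradiction.

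### Centers

Use the maps $E_x$ and $F$ of Section 2, and define the defect
$$D(x,s)=\sup_{z,z'\in B(0,1)}\Big(|zz'|-\frac{|E_x(sz)E_x(sz')|}{s}\Big).$$
By triangle comparison, $D(x,s')\le D(x,s)+o(1)$ for $s\le s'\le L_i/2$.

The defect is almost invariant along $\mathbb R^k$. Fix $A>0$. Let $x\in B(x_i,R_0)$, $s\le1$, $|y|\le2R_0$ and $|y-F(x)|\le As$. For large $i$, there is $x'\in F^{-1}(y)$ with
$$|xx'|\le2|y-F(x)|,\qquad D(x',s)\le D(x,s)+o(1).$$
Indeed, by Lemma 2.1, moving to $E_x(y-F(x))$ reduces the error in $F$ by a factor $o(1)$. Iteration gives $x'$. In the limit at scale $s$, the point $x'$ is a translate of $x$. The rays defining $E_{x'}$ are asymptotic to those defining $E_x$, so they are their translates.

Choose $\mu_i\to0$ so slowly that this remains true with $A=1/\mu_i$. For a small $\eta>0$ and $|y|\le2R_0$, set
$$r(y)=\inf\{s+\mu_i|y-F(x)|:\ x\in B(x_i,R_0),\ 0<s\le1,\ D(x,s)\le\eta\}.$$
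The function $r$ is $\mu_i$-Lipschitz and tends uniformly to zero as $i\to\infty$. By the preceding paragraph, there are points $x(y)\in F^{-1}(y)$ with
$$D(x(y),s)\le2\eta\qquad\text{for all }s>0\text{ with }2r(y)\le s\le L_i/2.\tag{6.1}$$
When $r(y)=0$, obtain $x(y)$ as a limit. For $(y,w)\in T$, put $\Phi(y,w)=E_{x(y)}(0,w)$.

**Lemma 6.2.** *Given $\sigma>0$, the following hold if $\eta$ is small and then $i$ is large. For $r(y)+|y-y'|\le s\le10R_0$, the map $E_{x(y)}$ changes distances in $B(0,s)$ by at most $\sigma s$, and*
$$|E_{x(y')}(z),\,E_{x(y)}(z+y'-y)|\le\sigma s\qquad(|z|\le s).$$
*For fixed small $\eta$, the maps $\Phi$ converge to the identity of $T$, uniformly on bounded sets.*

*Proof.* Otherwise let $\eta\to0$ along counterexamples, and rescale by $\max\{s,|x(y)x(y')|\}$. By (6.1), both $E_{x(y)}$ and $E_{x(y')}$ converge to isometries from $T$ onto the limit space. So the limit of $x(y')$ lies on the spine, at the point determined by $F$. In particular, $|x(y)x(y')|\le(1+o(1))s$. The two isometries are a bounded distance apart, so they differ by the corresponding translation. This proves the estimates.

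For the last assertion, let $z\in T$ be a limit of points $x(y)$. By (6.1), $T_zT$ is close to $T$. The cones splitting off $\mathbb R^{k+1}$ form a compact set that does not contain $T$. So $z$ lies on the spine if $\eta$ is small, and the assertion follows. ∎

### Large wedges

For each model, consider $\Phi\circ\Psi_\alpha$ near
$$K_\alpha=\{(y,w)\in B(0,R_0):\ w\in\Omega_\alpha(c_0)\cup\{0\},\ |w|\ge r(y)\}.$$
By Lemma 6.2, for $a=(y,w)$ and $b$ in $K_\alpha$, the error that $\Phi$ contributes to (3.1) is $\lesssim\sigma(|ab|+|w|)$. It is also at most $o_i^2$, for some sequence $o_i\to0$.

For small $\sigma$, Proposition 3.1 therefore applies with $\rho=\min\{\sqrt\sigma|w|,o_i\}$. It gives $\tau(\delta)$-embeddings $\psi_\alpha:K_\alpha\to X_i$ with
$$|\psi_\alpha(y,w),\,\Phi\Psi_\alpha(y,w)|\le\min\{\sqrt\sigma|w|,o_i\}.\tag{6.2}$$

Put $\chi(a)=\min\{1,\delta(|a|-10)_+\}$. For a label $(\alpha,C,w_0)$, define its *backbone* on $(\mathbb R^k\times C)\cap\Lambda B_0$ by
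$$\beta(a)=\psi_\alpha\big(a+\max\{r(y),\chi(a)/|w_0|\}\,w_0\big),\qquad a=(y,w).$$
The shift has Lipschitz constant at most $\max\{\mu_i|w_0|,\delta\}$. So for each fixed label, $\beta$ is an $\varepsilon_1$-embedding for large $i$. Its limit agrees with the standard root outside $B(0,10+1/\delta)$.

### Small wedges

For $q\in B(x_i,1)$, put $y=F(q)$ and $s=|q\,x(y)|$. For large $i$, we have $|y|\le2$ and $s\le2$. Call $q$

- *outer* if $s>0$ and $s\ge r(y)/\eta$;
- *inner* if $s<r(y)/\eta$;
- *central* if $s=r(y)=0$.

**Lemma 6.3.** *There are $c>0$ and $M$ such that the following holds for small $\eta$ and large $i$. If $q$ is outer, all points of $B(q,cs)$ are reached by at most $M$ modifications of backbones with labels among the first $M$. Their balls $\Lambda B$ lie in $B((y,0),2s)\cap\{|w|\ge s/2\}$.*

*Proof.* Choose $M$ to accommodate the outer roots. Let $c$ be a quarter of the smallest radius of the balls they capture.

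If the assertion fails, take counterexamples with $\eta\to0$ and $\sigma\to0$, and rescale by $s$ at $x(y)$. By (6.1), the spaces converge to $T$, and $q$ converges to a point of $\{0\}\times\Sigma$. Since $r(y)/s\to0$, Lemma 6.2 and (6.2) show that the rescaled backbones are lifts of the outer roots. This contradicts capture. ∎

Now fix $\sigma$ and $\eta$ so that Lemmas 6.2 and 6.3 hold, $\sqrt\sigma\ll\sigma_0$, and $\eta\ll\varepsilon$.

**Lemma 6.4.** *There is $M$ such that the following holds for large $i$. If $q$ is inner, all points of $B(q,r(y))$ are reached by at most $M$ modifications of backbones with labels among the first $M$. Their balls $\Lambda B$ lie in $B((y,0),Mr(y))$.*

*Proof.* Otherwise, along a subsequence, take inner points $q$ for which the assertion fails with $M\to\infty$. Rescale by $r(y)$ at $x(y)$. We obtain a limit $Y=\mathbb R^k\times Y'$, a radial contraction $E$, and limits of the maps $\psi_\alpha$. By (6.1), (6.2) and Lemma 6.2, these satisfy the assumptions of Proposition 5.1. The points $q$ converge to some $q_\infty\in Y$.

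Let $z\in B(q_\infty,2)$ be the limit of points $z_i$. If $D(z_i,r(y)/2)\le\eta$ for large $i$, the definition of $r$ gives
$$r(y)\le r(y)/2+O(\mu_i)\,r(y),$$
which is impossible. Hence the radial contraction $T\to(Y,z)$ is not an isometry. Neither is its composition with $\log_z$. It follows that $T_zY<T$, and so $T_zY\in\mathcal U$.

Since $\mathcal U$ is open, a small ball about $z$ is captured by straight roots. By Proposition 5.1, it is captured by finitely many roots with maps $\psi_\alpha(\cdot+w_0)$. The halves of finitely many such balls cover $B(q_\infty,2)$.

In the rescaled coordinates, the function $r$ converges to $1$ on bounded sets. So the rescaled backbones are lifts of these roots. Capture gives a finite value of $M$, a contradiction. ∎

### Assembly

*Proof of Proposition 6.1.* Apply the $5r$-covering lemma separately to the outer and the inner points. We obtain two countable families of the balls in Lemmas 6.3 and 6.4. They cover all these points, and within each family the balls shrunk by the factor $5$ are disjoint.

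Call two members of a family adjacent if their Euclidean regions, as specified in the lemmas, meet. Adjacent members have comparable radii. For outer points this follows from the shape of the regions, and for inner points from $\mu_i\to0$. By Lemma 6.2, the distance between their centers is at most a fixed multiple of the radius.

By doubling, each member has boundedly many neighbors, independently of $i$. So we can color both families with boundedly many colors, giving different colors to adjacent members.

Sort all the modifications by family, color, label, and position in the list of at most $M$ modifications belonging to one ball. There are boundedly many classes. Each concerns a single backbone, and its balls $\Lambda B$ are disjoint and contained in $B(0,10)$. For large $i$, assign to each class its own root in $\mathcal R_i$ with the same label.

By Corollary 3.6, there is an $\varepsilon/2$-embedding that equals the backbone on $B(0,10)$ and the given lift outside $B_0$. Insert all the modifications in the class by Lemma 4.3. This produces modifications of the given lifts that reach every outer and inner point.

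Use one more root in the same way, with nothing inserted. For a central point we have $q=x(y)=\beta(y,0)$, and $(y,0)$ lies in the $k$-dimensional face of the wedge. By (6.1), $\operatorname{rk}_\varepsilon(q)\ge k$. So the central points are reached too. This contradicts the choice of the given lifts. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.1.* The cones outside $\mathcal U$ form a compact set. If it is nonempty, it has a minimal element, because the order is closed and every chain therefore has a lower bound. This element is good by Proposition 6.1, contrary to Lemma 4.4. So all cones lie in $\mathcal U$.

Consequently, every point of every $Y\in\mathcal L$ is the center of a ball captured by straight roots. Let $(X_i,x_i)\to Y$ be admissible. By compactness and Corollary 3.6, modifications of a fixed finite family of roots reach all points of $B(x_i,1)$ for large $i$.

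For each root, take a cube between $B$ and $\Lambda B$, intersect it with $W$, and triangulate. This gives a fixed finite family of $\varepsilon$-embedded simplices. Each $q\in B(x_i,1)$ lies in the image of a face of dimension at most $\operatorname{rk}_\varepsilon(q)$.

Arguing by contradiction, we obtain $R$ and $M_0$, depending only on $N$ and $\varepsilon$, with this property. The unit ball of every $R$-admissible space has such a cover by at most $M_0$ simplices, of diameter at most $M_0$ and, in positive dimension, inradius at least $1/M_0$. We may assume $R\ge10M_0$.

Cover $B(p,r)$ by boundedly many balls of radius $r/R^2$ centered in it. Apply this statement to each after rescaling, and discard the simplices whose images miss the corresponding ball. ∎

*Proof of Corollary 1.2.* Apply Theorem 1.1 in a small ball about $p$, which has dimension $d$ by [LN, Theorem 1.2]. The images containing $p$ cover a neighborhood of $p$. Near the preimage of $p$, each simplex coincides with a polyhedral cone. Subdividing these into simplicial cones gives the first assertion.

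For the second, we may decrease $\varepsilon$. By (A) and compactness, $\operatorname{rk}_\varepsilon(q)\ge d$ implies that $T_qX$ is close to $\mathbb R^d$. Proposition 3.1 and Lemma 2.2(3) then give a chart about $q$. So non-manifold points have rank at most $d-1$, and Theorem 1.1(3) applies. ∎

*Proof of Corollary 1.3.* A finite union of doubling sets is doubling. Conversely, apply Theorem 1.1 with $r\to\infty$. Along a subsequence, the number and dimensions of the simplices are constant, and each image either stays at bounded distance from $p$ or tends to infinity.

Translate the simplices of the first kind so that the origin is mapped within bounded distance of $p$. Their diameters and inradii are comparable to $r$. So they subconverge to translates of products of Euclidean spaces with simplicial cones. By the Arzelà–Ascoli theorem, the maps subconverge to $\varepsilon$-embeddings, whose images cover the space. Subdivide the limits into simplicial cones. ∎

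## References

- **[BH]** M. Bridson and A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.
- **[BBI]** D. Burago, Yu. Burago and S. Ivanov, *A course in metric geometry*, Amer. Math. Soc., 2001.
- **[CJN]** J. Cheeger, W. Jiang and A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, *Ann. of Math.* 193 (2021).
- **[CN]** J. Cheeger and A. Naber, Lower bounds on Ricci curvature and quantitative behavior of singular sets, *Invent. Math.* 191 (2013).
- **[K]** B. Kleiner, The local structure of length spaces with curvature bounded above, *Math. Z.* 231 (1999).
- **[Le]** N. Lebedeva, Compactness and bi-Lipschitz stability of Alexandrov spaces, arXiv:2612.29362.
- **[Ly]** A. Lytchak, Rigidity of spherical buildings and joins, *Geom. Funct. Anal.* 15 (2005).
- **[LN]** A. Lytchak and K. Nagano, Geodesically complete spaces with an upper curvature bound, *Geom. Funct. Anal.* 29 (2019).
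- **[LS]** A. Lytchak and S. Stadler, Curvature bounds of subsets in dimension two, *J. Differential Geom.* 127 (2024).
- **[N1]** K. Nagano, Asymptotic topological regularity of CAT(0) spaces, arXiv:2104.01330.
- **[N2]** K. Nagano, Wall singularity of spaces with an upper curvature bound, arXiv:2601.22673.
- **[NSY1]** K. Nagano, T. Shioya and T. Yamaguchi, Two-dimensional metric spaces with curvature bounded above, I, *Geom. Topol.* 28 (2024), 3023–3093.
- **[NSY2]** K. Nagano, T. Shioya and T. Yamaguchi, Two-dimensional metric spaces with curvature bounded above II, arXiv:2308.16398.
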